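# Polynomial Savings for Cyclic Shifts through Nested Lattice Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Sum-Index problem, Alice and Bob hold the same table of $n$ bits and separate indices $x$ and $y$. Each sends one message to a referee, who knows both indices and must output entry $x+y \bmod n$. To our knowledge, the best previous protocol, due to Ambainis (1996), uses $n^{1-o(1)}$ bits, and it has been open whether a polynomial saving is possible. This paper gives a deterministic protocol with $O(n^{0.83})$ bits. The idea comes from compute-and-forward: the indices are dithered and mapped to lattice codewords whose integer sum determines the modular sum. With $k$ indices, the exponent falls to $O(\log k/\sqrt k)$. A lattice embedding also shows that every Toeplitz or Fourier matrix can be brought to rank $n^{1-\delta}$ by changing $n^{\epsilon}$ entries in each row and column, where earlier results gave rank $n^{1-o(1)}$.

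**Index Terms.** Simultaneous messages, Sum-Index, generalized addressing function, nested lattice codes, matrix rigidity.

## I. Introduction

Shifting a string cyclically is one of the simplest operations for which superlinear circuit lower bounds have been sought. Valiant's analysis of logarithmic-depth circuits [1] leads from this question to a communication game. Two speakers see a table of $n$ bits. One of them also sees the amount of the shift, and the other sees the position of an output bit. A referee, who sees both numbers but not the table, must determine that output bit from one message per speaker. Sending the whole table takes $n$ bits, and $\Omega(\sqrt n)$ bits are necessary [2], [3].

Three kinds of strategy have improved on the trivial bounds for this game and its algebraic relatives:

- *Combinatorial protocols:* For the cyclic group, Pudlák, Rödl, and Sgall [2] used $O(n\log\log n/\log n)$ bits. Ambainis [4] reduced this to $O(n\log^{1/4}n/2^{\sqrt{\log n}})$.
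- *Degree splitting:* When the indices lie in $\mathbb Z_2^t$ with $n=2^t$, the table can be written as a polynomial whose monomials are shared out between the speakers. Babai, Gál, Kimmel, and Lokam [3] obtained $O(n^{0.92})$ bits in this way, and Ambainis and Lokam [5] obtained $O(n^{0.73})$.
- *Low-rank plus sparse decompositions:* Hadamard matrices [6] and convolution matrices of $\mathbb F_p^t$ [7] are close to matrices of rank $n^{1-\delta}$. For cyclic groups, Dvir and Liu [8] reached a rank that is $o(n)$ but still $n^{1-o(1)}$.

All of the polynomial savings in this list concern high powers of a small group. A cyclic group of prime order has no such product structure, and writing its elements in digits introduces carries.

In this paper, we obtain polynomial savings for every cyclic group. We borrow the central idea of Nazer and Gastpar's compute-and-forward strategy [9]. They map finite field messages onto a nested lattice code, so that a sum of codewords taken without modular reduction still determines the sum of the messages. Dithering makes the codewords independent and uniform for every choice of messages. We encode the indices in the same way. The table then becomes a function on $\mathbb Z^d$, and it only has to be evaluated at typical sums of codewords. These sums can be covered by regions on which the table is a polynomial of low degree, where degree splitting applies.

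### A. Related Work

The game is called the generalized addressing function in [3], [5] and Sum-Index in [10]. With a constant number of speakers, the earlier bounds for cyclic groups that we know of are all $n^{1-o(1)}$. Ambainis [4] reached $O(n^\epsilon)$ bits with polylogarithmically many speakers. Kosowski, Uznański, and Viennot [10] showed that the Sum-Index complexity, divided by $2^{O(\sqrt{\log n})}$, is a lower bound for distance labels in sparse graphs. They offered this as evidence that such labels need $n^{1-o(1)}$ bits. Our result shows that this reduction cannot yield such a bound.

Several of our ingredients are known. Dithered nested lattice codes come from Erez and Zamir [11] and from [9], and the averaging over lattices follows Loeliger [12]. Degree splitting is from [3], and its use on each member of a covering is from [5]. Our count of the regions that each speaker must consider is the one familiar from Wyner–Ziv coding [13]. Linial and Shraibman [14] exploited the typical behavior of carries in a different game, Exactly-$N$.

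For rigidity, we use the arguments behind the non-rigidity of convolution over $\mathbb F_p^t$ [7] and of Kronecker powers [15], and we include their proofs. Digit expansions were applied to the rigidity of Vandermonde matrices in [16]. Over the complex field, we use the theorem of [8] at one fixed size and amplify it.

### B. Summary of Paper Results

- Theorem 1 gives an achievable exponent for two speakers in terms of three random variables. Theorem 2 evaluates it to get $O(n^{0.83})$ bits.
- Theorem 3 treats $k$ speakers. The exponent tends to zero as $k$ grows, and $O(\log^2 n)$ speakers need only polylogarithmically many bits.
- Theorems 4 and 5 give polynomial rank savings for Toeplitz and Fourier matrices, and a protocol with messages of $n^{1-\delta}$ and $n^\epsilon$ bits.
- Theorem 6 recalls the known lower bound. It does not match Theorem 2, and we do not determine the optimal exponent.

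## II. Problem Statement

We write $\log$ for the binary logarithm and $\ln$ for the natural logarithm. Entropies are in nats and message lengths are in bits. Let $[n]=\{0,\dots,n-1\}$. Boldface lowercase letters denote vectors.

**Definition 1 (Sum-Index).** The input is a table $A:\mathbb Z_n\to\{0,1\}$ and indices $x_1,\dots,x_k\in\mathbb Z_n$. Speaker $j$ sees $A$ and every index except $x_j$, and sends a message of fixed length. The referee sees all indices and all messages, and must output $A(x_1+\dots+x_k)$. Protocols are deterministic and must be correct on every input. Let $\mathrm{SI}_k(n)$ be the least possible length of the longest message.

For $k=2$ we write $\mathrm{SI}(n)$. In this case, Alice sees $(A,x)$ and Bob sees $(A,y)$.

**Remark 1.** If $N\ge kn$, then $\mathrm{SI}_k(n)\le \mathrm{SI}_k(N)$. Indeed, a sum of $k$ elements of $[n]$ does not wrap around modulo $N$, so we can use the table $s\mapsto A(s\bmod n)$ on $[N]$.

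**Definition 2 (Lattice Sum-Index).** For a finite set $E\subseteq(\mathbb Z^d)^k$, define $\mathrm{SI}(E)$ in the same way, with a table $F:\mathbb Z^d\to\{0,1\}$ and indices $(\mathbf u_1,\dots,\mathbf u_k)$ promised to lie in $E$. The required output is $F(\mathbf u_1+\dots+\mathbf u_k)$.

**Definition 3 (Weight).** The weight of an integer is its position in the list $0,1,-1,2,-2,\dots$, so that
$$w(z)=\begin{cases}2z-1,& z>0,\\ -2z,& z\le 0.\end{cases}$$
For a vector, $w(\mathbf z)=\sum_i w(z_i)$.

**Definition 4 (Decomposable Matrices).** A matrix is *$s$-sparse* if every row and every column has at most $s$ nonzero entries. It is *$(r,s)$-decomposable* if it is the sum of a matrix of rank at most $r$ and an $s$-sparse matrix.

We will also use the increasing function
$$g(\mu)=(1+\mu)\ln(1+\mu)-\mu\ln\mu=\inf_{0<t<1}\big(-\ln(1-t)-\mu\ln t\big),\tag{1}$$
with $g(0)=0$. Since $\binom{d+m}{d}t^m(1-t)^d\le1$, the number of monomials of degree at most $m$ in $d$ variables satisfies
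$$\binom{d+m}{d}\le e^{d\,g(m/d)}.\tag{2}$$

## III. Main Results

Our first theorem turns a distribution of digits into a protocol. The variables $X$ and $Y$ describe one coordinate of the two codewords, and $C$ describes the center of a region containing their sum.

**Theorem 1.** *Let $X,Y,C$ be integer-valued random variables with finite support. Assume that $X$ and $Y$ are independent and nonconstant, and that $(X,Y,C)$ and $(Y,X,C)$ have the same distribution. Put $\mu=\mathbb E\,w(X+Y-C)$. Then $\mathrm{SI}(n)\le n^{\rho+o(1)}$, where*
$$\rho=\frac{I(Y;C\mid X)+g(\mu/2)}{H(X)}.$$

The proof is in Section V-B.

**Example 1.** Let $X$ and $Y$ be uniform on $[m]$ and let $C=m-1$. Then
$$\mu\le2\,\mathbb E|X+Y-C|=\frac{2(m^2-1)}{3m}\le\frac{2m}3 .$$
Since $g(a)\le1+\ln(1+a)$, the choice $m=30$ gives $\rho\le\ln(11e)/\ln 30<1$. This already proves that a polynomial saving is possible.

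Shaping the digits and using many centers gives a much better exponent.

**Theorem 2.** *The Sum-Index problem over $\mathbb Z_n$ satisfies $\mathrm{SI}(n)=O(n^{0.83})$.*

The Appendix gives a distribution with $\rho<0.829$, which proves this.

**Theorem 3.** *Let $k\ge2$ and $d=\lceil\log(kn)\rceil$. Then*
$$\mathrm{SI}_k(n)\le(2kd+1)\binom{d+\lfloor 2d/\sqrt k\rfloor}{d}\Big\lceil\log\big(4d\sqrt k\big)\Big\rceil .$$

The proof is in Section V-C. For fixed $k$, inequality (2) turns this into $n^{g(2/\sqrt k)/\ln2+o(1)}$, and $g(2/\sqrt k)=O(\log k/\sqrt k)$. For $k=\lceil5\log^2n\rceil$ and large $n$, the binomial coefficient equals one, so each speaker sends $O(\log^3n\,\log\log n)$ bits.

**Theorem 4.** *Let $\mathbb K$ be the complex field or any field of positive characteristic, and let $\epsilon>0$. There is a $\delta>0$, depending only on $\epsilon$ and the characteristic, with the following property. For every large $n$, there is a set $\Gamma\subseteq[n]^2$ with at most $n^\epsilon$ positions in each row and column, such that every $n\times n$ Toeplitz matrix over $\mathbb K$ is the sum of a matrix of rank at most $n^{1-\delta}$ and a matrix supported on $\Gamma$. The same statement holds for Hankel matrices.*

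The proof is in Section VI. Note that $\Gamma$ does not depend on the matrix.

**Theorem 5.** *For every $\epsilon>0$, there is a $\delta>0$ such that the following hold for all large $n$.*

1. *The complex Fourier matrix of order $n$ is $(n^{1-\delta},n^\epsilon)$-decomposable.*
2. *Sum-Index has a protocol in which Alice sends at most $n^{1-\delta}$ parities of the table and Bob sends at most $n^\epsilon$ of its entries.*

*Proof.* The standard identity
$$\omega^{ij}=\omega^{-\binom i2}\,\omega^{\binom{i+j}2}\,\omega^{-\binom j2}\tag{3}$$
shows that the Fourier matrix is a Hankel matrix with rescaled rows and columns. Theorem 4 gives the first claim.

For the second, let $\Pi_x$ be the Toeplitz matrix over $\mathbb F_2$ with $(\Pi_xA)_y=A(x+y)$. Write $\Pi_x=L_x+S_x$ as in Theorem 4. Alice sends the inner products of $A$ with a fixed basis of the row space of $L_x$. Bob sends $A(z)$ for every $z$ with $(y,z)\in\Gamma$. The referee can now compute both $(L_xA)_y$ and $(S_xA)_y$. ∎

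**Remark 2.** In the language of circuits, the second claim says that all cyclic shifts can be computed with $n^{1-\delta}$ common bits. Besides these bits and the amount of the shift, each output reads $n^\epsilon$ inputs at fixed positions.

## IV. Nested Lattice Codes

This section reduces the cyclic problem to the lattice problem of Definition 2.

**Definition 5 (Nested Lattice Code).** Let $\phi:\mathbb Z^d\to\mathbb Z_N$ be a homomorphism. The fine lattice is $\mathbb Z^d$ and the coarse lattice is $\ker\phi$. A *codebook* is a set $B\subseteq\mathbb Z^d$ on which $\phi$ is injective.

A sum of codewords need not lie in $B$, but applying $\phi$ to it still gives the sum of the encoded elements. Dithers deal with the elements that have no codeword and with the tuples of codewords that we wish to avoid.

**Lemma 1 (Dithering).** *Let $B$ be a codebook for $\phi:\mathbb Z^d\to\mathbb Z_N$, and let $E\subseteq B^k$ be nonempty. Then*
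$$\mathrm{SI}_k(N)\le T\cdot\mathrm{SI}(E),\qquad T=\left\lfloor\frac{kN^k\ln N}{|E|}\right\rfloor+1 .$$

*Proof.* Say that a dither $\boldsymbol\tau\in\mathbb Z_N^k$ *serves* $(x_1,\dots,x_k)$ if there is a tuple $(\mathbf u_1,\dots,\mathbf u_k)\in E$ with $\phi(\mathbf u_j)=x_j+\tau_j$ for all $j$. A uniform dither serves a given input with probability $|E|/N^k$. Hence $T$ independent dithers all fail with probability at most $\exp(-T|E|/N^k)<N^{-k}$. By the union bound, some fixed list of $T$ dithers serves every input.

For each dither on the list, the speakers run the lattice protocol on the table
$$F(\mathbf s)=A\big(\phi(\mathbf s)-\tau_1-\dots-\tau_k\big).$$
A speaker who sees $x_j$ can find $\mathbf u_j$, because $\phi$ is injective on $B$. A speaker whose view is inconsistent with the promise sends zeros. The referee selects a dither that serves the input and obtains $F(\sum_j\mathbf u_j)=A(\sum_jx_j)$. ∎

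The next lemma lets us prescribe the shape of the codebook. The shape does not have to tile space.

**Lemma 2 (Shaping).** *Let $B_0\subseteq\mathbb Z^d$ and $E_0\subseteq B_0^2$. Let $p\ge4|B_0|$ be a prime such that the points of $B_0$ are distinct modulo $p$. Then there are a homomorphism $\phi:\mathbb Z^d\to\mathbb Z_p$ and a codebook $B\subseteq B_0$ with $|E_0\cap B^2|\ge|E_0|/2$.*

*Proof.* Let $\phi(\mathbf u)=\langle\mathbf a,\mathbf u\rangle\bmod p$, with $\mathbf a$ uniform on $\mathbb Z_p^d$. Two distinct points of $B_0$ have the same image with probability $1/p$. Let $B$ consist of the points whose image is shared with no other point of $B_0$. Each point is excluded with probability at most $1/4$, so each pair in $E_0$ survives with probability at least $1/2$. Some choice of $\mathbf a$ attains at least the expected number of surviving pairs. ∎

## V. Reading the Table at a Sum of Codewords

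The protocol has four steps:

1. The indices are dithered and mapped to codewords.
2. Near each relevant center, the table is interpolated by a polynomial.
3. Each speaker sends the part of this polynomial that has low degree in the codeword the speaker cannot see.
4. The referee selects a suitable dither and center, and evaluates the polynomial.

### A. A Single Center

**Lemma 3.** *Let $D\ge1$ be an integer and $\ell>D$ a prime. Every function from $Z_D=\{\mathbf z\in\mathbb Z^d:w(\mathbf z)\le D\}$ to $\mathbb F_\ell$ agrees on $Z_D$ with a polynomial over $\mathbb F_\ell$ of total degree at most $D$.*

*Proof.* Let $a_j$ be the integer of weight $j$. The numbers $a_0,\dots,a_D$ form an interval of integers, so they are distinct modulo $\ell$. For $\mathbf z\in Z_D$, define the Newton polynomial
$$P_{\mathbf z}(\mathbf s)=\prod_{i=1}^d\ \prod_{0\le j<w(z_i)}(s_i-a_j),$$
which has degree $w(\mathbf z)\le D$. We have $P_{\mathbf z}(\mathbf z)\neq0$. For $\mathbf s\in Z_D$, we also have $P_{\mathbf z}(\mathbf s)=0$ unless $w(s_i)\ge w(z_i)$ for all $i$. If $Z_D$ is ordered by weight, the matrix $(P_{\mathbf z}(\mathbf s))$ is therefore triangular with nonzero diagonal. Its rows span all functions on $Z_D$. ∎

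**Lemma 4.** *Fix $\mathbf c\in\mathbb Z^d$ and an integer $D\ge1$. There is a lattice protocol that is correct whenever $w(\mathbf u_1+\dots+\mathbf u_k-\mathbf c)\le D$, in which each speaker sends*
$$\binom{d+\lfloor D/k\rfloor}{d}\lceil\log(2D)\rceil$$
*bits.*

*Proof.* Choose a prime $\ell$ with $D<\ell\le2D$. Every speaker computes the same polynomial $P$ from Lemma 3, with $P(\mathbf z)=F(\mathbf c+\mathbf z)$ on $Z_D$.

Expand $P(\mathbf u_1+\dots+\mathbf u_k-\mathbf c)$ as a polynomial in $k$ blocks of variables. Each monomial has degree at most $\lfloor D/k\rfloor$ in some block. Assign the monomial to the first such block.

Speaker $j$ adds the terms assigned to block $j$ and substitutes the known values of the other blocks. What remains is a polynomial in $\mathbf u_j$ of degree at most $\lfloor D/k\rfloor$, and the speaker sends its coefficients. The referee evaluates the $k$ polynomials and adds the results. Under the stated condition, the sum is $F(\mathbf u_1+\dots+\mathbf u_k)$. ∎

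### B. Two Speakers

*Proof of Theorem 1.* We may approximate the distribution of $X$ and the conditional distribution of $C$ given $(X,Y)$ by rational ones, preserving the hypotheses. Since $\rho$ is continuous, it suffices to treat rational distributions.

We use the standard estimates for types [17, Ch. 2]. If $d$ is a multiple of the common denominator, a type class of entropy $H$ has between $e^{dH}/d^{O(1)}$ and $e^{dH}$ elements. The same holds for conditional type classes and conditional entropy. Implied constants depend only on the distribution.

*The code.* Choose a prime $p$ with $2n\le p\le4n$. Let $d$ be the largest multiple of the common denominator with $e^{dH(X)}\le p/4$. Then $e^{dH(X)}=\Theta(n)$.

Let $B_0$ be the type class of $X$ and $E_0$ the type class of $(X,Y)$. We have $|B_0|\le p/4$, and independence gives $|E_0|\ge p^2/d^{O(1)}$. For large $n$, the prime $p$ exceeds the diameter of the support of $X$, so Lemma 2 applies. Remark 1 and Lemma 1, with $E=E_0\cap B^2$, give
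$$\mathrm{SI}(n)\le\mathrm{SI}(p)\le d^{O(1)}\,\mathrm{SI}(E_0).\tag{4}$$

*The centers.* Call $\mathbf c$ *compatible* with $\mathbf u\in B_0$ if $(\mathbf u,\mathbf c)$ has the type of $(X,C)$. Say that $\mathbf c$ *covers* $(\mathbf u,\mathbf v)\in E_0$ if $(\mathbf u,\mathbf v,\mathbf c)$ has the type of $(X,Y,C)$. In that case, $w(\mathbf u+\mathbf v-\mathbf c)=\mu d$. By symmetry, $\mathbf c$ is then compatible with both $\mathbf u$ and $\mathbf v$.

Each point of $B_0$ has the same number $N_1$ of compatible vectors, and each pair in $E_0$ has the same number $N_2$ of covering vectors. These numbers satisfy
$$1\le N_1/N_2\le d^{O(1)}e^{d\,I(Y;C\mid X)} .$$

Put $\kappa=\ln(4|E_0|)=O(d)$. Select each vector in the type class of $C$ independently with probability $\min(1,\kappa/N_2)$. A given pair is left uncovered with probability at most $e^{-\kappa}$. The number $W$ of selected vectors compatible with a given point satisfies $\mathbb E\,e^W\le\exp(2\kappa N_1/N_2)$. Markov's inequality gives
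$$\Pr\big(W\ge3\kappa N_1/N_2\big)\le e^{-\kappa}.$$
Since $(|E_0|+|B_0|)e^{-\kappa}\le1/2$, we can fix a selection that covers every pair and has fewer than $3\kappa N_1/N_2$ centers compatible with each point.

*The messages.* Let $D=\max(1,\mu d)$. Alice sends her message from Lemma 4 for every selected center compatible with $\mathbf u$, in lexicographic order, and pads the result to a fixed length. Bob does the same for $\mathbf v$.

The referee knows $\mathbf u$ and $\mathbf v$, and hence both lists of centers. A center that covers $(\mathbf u,\mathbf v)$ appears on both lists, and its two messages determine $F(\mathbf u+\mathbf v)$. By (2),
$$\mathrm{SI}(E_0)\le d^{O(1)}\exp\big(d\,[\,I(Y;C\mid X)+g(\mu/2)\,]\big)\le n^\rho(\log n)^{O(1)} .$$
Together with (4), this proves the theorem. ∎

### C. Many Speakers

A sum of $k$ independent bits deviates from its mean by about $\sqrt k$, while the degree is divided among $k$ speakers. This is the source of the exponent in Theorem 3.

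*Proof of Theorem 3.* Let $N=2^d$, $B=\{0,1\}^d$, and $\phi(\mathbf u)=\sum_iu_i2^{i-1}\bmod N$. Let every coordinate of $\mathbf c$ be $\lfloor k/2\rfloor$.

For every integer $b$, we have $w(b-\lfloor k/2\rfloor)\le2|b-k/2|$. If $b$ is a sum of $k$ independent uniform bits, the right side has mean at most $\sqrt k$. Put $D=\lfloor2d\sqrt k\rfloor$. By Markov's inequality, the set
$$E=\Big\{(\mathbf u_1,\dots,\mathbf u_k)\in B^k:\ w\Big(\sum_j\mathbf u_j-\mathbf c\Big)\le D\Big\}$$
has at least $N^k/2$ elements. Lemma 1 therefore needs at most $2kd+1$ dithers. Lemma 4 bounds $\mathrm{SI}(E)$, and Remark 1 transfers the result from $N$ to $n$. ∎

## VI. Toeplitz and Fourier Matrices

We again replace each index by a lattice point, now its vector of $d$ digits in a large fixed base $q$. Adding without carries enlarges the set of sums by a factor of about $2^d$. This factor will affect only the number of rows of a certain matrix, whose rank we bound through its columns.

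Decomposability is preserved by transposing, by passing to submatrices, and by permuting or scaling rows and columns. The product of an $(r_1,s_1)$-decomposable matrix and an $(r_2,s_2)$-decomposable matrix is $(r_1+r_2,s_1s_2)$-decomposable, because
$$(L_1+S_1)(L_2+S_2)=S_1S_2+L_1(L_2+S_2)+S_1L_2 .\tag{5}$$

### A. Product Structures

The following lemma is essentially contained in [7] and [15].

**Lemma 5.** *Fix an integer $Q\ge2$ and $\gamma>0$. There is a $\delta>0$ such that, for all large $d$ and over any field, the following matrices are $(Q^{(1-\delta)d},Q^{\gamma d})$-decomposable:*

1. *$M^{\otimes d}$, for every $Q\times Q$ matrix $M$;*
2. *$(f(\mathbf a-\mathbf b))_{\mathbf a,\mathbf b\in\mathbb F_Q^d}$, for every function $f$, provided that $Q$ is the characteristic of the field.*

*Proof.* Call a matrix indexed by $[Q]^d$ *monotone* if its $(\mathbf a,\mathbf b)$ entry vanishes unless $a_i\le b_i$ for all $i$. Choose $\beta>0$ with $g(2\beta)\le(\gamma/5)\ln Q$.

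In a monotone matrix, set to zero all rows and columns whose coordinate sum differs from $d(Q-1)/2$ by more than $\beta d$. By Hoeffding's inequality, this is a change of rank at most $4Q^d\exp(-2\beta^2d/Q^2)$. At each remaining nonzero entry, $\mathbf b-\mathbf a$ is a nonnegative vector with sum at most $2\beta d$. By (2), what remains is $Q^{\gamma d/5}$-sparse.

In view of (5), it suffices to write each matrix in the lemma as a product of permutation matrices and at most five matrices that are monotone or have monotone transpose.

Every square matrix is the product of a permutation matrix, a lower triangular matrix, and an upper triangular matrix. Kronecker products of upper triangular matrices are monotone. Thus $M^{\otimes d}$ needs two such factors.

The second matrix is a linear combination of Kronecker products of powers of the $Q\times Q$ cyclic shift $J$. In characteristic $Q$, we have $(J-I)^Q=0$, so $J=M^{-1}UM$ with $U$ upper triangular. The matrix is therefore $(M^{-1})^{\otimes d}\,W\,M^{\otimes d}$ with $W$ monotone, and five factors suffice. ∎

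### B. A Single Digit

For the complex field only, we use the following weak form of the main theorem of [8].

**Lemma 6 (Dvir–Liu).** *For all $\gamma,\eta>0$ and all sufficiently large $N$, every complex $N\times N$ circulant matrix is $(\eta N,N^\gamma)$-decomposable over $\mathbb C$.*

**Lemma 7.** *Fix $\gamma,\eta>0$ and a characteristic. For arbitrarily large $q$, there are a field $\mathbb K_0$ and a set $\Omega$ of $2q$ elements of $\mathbb K_0$ such that the $2q\times q$ matrix*
$$V=(a^j)_{a\in\Omega,\ j\in[q]}$$
*factors as $V=V'M$, where $M$ is $q\times q$ and $V'$ is $(\eta q,q^\gamma)$-decomposable. Here $\mathbb K_0=\mathbb C$ in characteristic zero, and $\mathbb K_0$ is a finite field of the given characteristic otherwise. We use the convention $0^0=1$.*

*Proof.* In characteristic zero, let $\Omega$ be the set of $2q$-th roots of unity and let $M=I$. By (3), rescaling the rows and columns of $V$ and reversing its columns gives a Toeplitz matrix. This is a submatrix of a circulant matrix of order $4q$. Apply Lemma 6 with parameters $\gamma/2$ and $\eta/4$.

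In characteristic $p$, let $q=p^m$ and $\mathbb K_0=\mathbb F_{q^2}$. Choose $\theta\in\mathbb K_0\setminus\mathbb F_q$ and put $\Omega=\mathbb F_q\cup(\theta+\mathbb F_q)$. Every polynomial $P$ of degree less than $q$ satisfies
$$P(z)=\sum_{a\in\mathbb F_q}P(a)\big(1-(z-a)^{q-1}\big),$$
since both sides have degree less than $q$ and agree on $\mathbb F_q$. Hence
$$V=\begin{bmatrix}I\\G\end{bmatrix}M,\qquad M=(a^j)_{a\in\mathbb F_q,\,j\in[q]},\qquad G_{b,a}=1-(\theta+b-a)^{q-1}.$$
The entry $G_{b,a}$ depends only on $b-a$, which lies in the additive group $\mathbb F_p^m$. By Lemma 5 with $Q=p$, the matrix $G$ is $(q^{1-\delta},q^{\gamma/2})$-decomposable for some fixed $\delta>0$ and all large $m$. Stacking the identity on top adds at most one to the sparsity. Taking $m$ large completes the proof. ∎

### C. Many Digits

*Proof of Theorem 4.* Reversing the columns exchanges Toeplitz and Hankel matrices, so we treat the Hankel case. Assume $\epsilon<1$, and set $\gamma=\epsilon/9$ and $\eta=4^{-1/\gamma}$. Fix $q$ and $V=V'M$ from Lemma 7, with $q^\gamma\ge4$. Write $V'=L+S$, where $L$ has rank at most $\eta q$ and $S$ is $q^\gamma$-sparse. Let $d=\lceil\log n/\log q\rceil$.

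Expand $(L+S)^{\otimes d}$ into $2^d$ terms. Since $S$ has only $q$ columns, a term with at least $\gamma d$ factors equal to $L$ has rank at most $\eta^{\gamma d}q^d=(q/4)^d$. These terms have total rank at most $(q/2)^d$.

Each remaining term is $(2q)^{\gamma d}q^{\gamma d}$-sparse. Their sum is $q^{3\gamma d}$-sparse, because $2^{1+\gamma}\le q^\gamma$. Applying Lemma 5 to $M^{\otimes d}$ and using (5), we obtain
$$V^{\otimes d}=L_d+S_d,\qquad \operatorname{rank}L_d\le q^{(1-\delta_1)d},\qquad S_d\text{ is }q^{4\gamma d}\text{-sparse},\tag{6}$$
for some $\delta_1>0$ and all large $d$.

Let $H=(h(x+y))_{x,y\in[n]}$ be a Hankel matrix over $\mathbb K$, and extend $h$ by zero to all integers. Let $\mathbb K'$ be the field generated by $\mathbb K$ and $\mathbb K_0$. Put $\phi(\mathbf s)=\sum_is_iq^{i-1}$, and identify each $x\in[n]$ with its preimage in $[q]^d$.

The square Vandermonde matrix on $\Omega$ is invertible, and so is its $d$-th Kronecker power. There are therefore coefficients $\lambda_{\mathbf a}\in\mathbb K'$ with
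$$h(\phi(\mathbf s))=\sum_{\mathbf a\in\Omega^d}\lambda_{\mathbf a}\prod_{i=1}^da_i^{s_i}\qquad\text{for all }\mathbf s\in[2q]^d .$$
Take $\mathbf s=\mathbf u+\mathbf v$ with $\mathbf u,\mathbf v\in[q]^d$. Since $\phi(\mathbf u+\mathbf v)=\phi(\mathbf u)+\phi(\mathbf v)$, the matrix $H$ is a submatrix of
$$(V^{\otimes d})^{T}\operatorname{diag}(\lambda)\,V^{\otimes d}.$$

By (6), this product differs from $S_d^T\operatorname{diag}(\lambda)S_d$ by a matrix of rank at most $2q^{(1-\delta_1)d}$. Let $\Gamma$ be the set of pairs $(x,y)$ whose columns in $S_d$ are both nonzero in some common row. This set does not depend on $h$. It contains the support of the relevant submatrix of $S_d^T\operatorname{diag}(\lambda)S_d$. For large $n$, it has at most
$$q^{8\gamma d}\le(qn)^{8\epsilon/9}\le n^\epsilon$$
positions in each row and column.

It remains to return from $\mathbb K'$ to $\mathbb K$. The degree $e=[\mathbb K':\mathbb K]$ is bounded in terms of $q$. Apply a $\mathbb K$-linear map $\pi:\mathbb K'\to\mathbb K$ with $\pi(1)=1$ to every entry. This fixes $H$ and does not enlarge supports. It multiplies ranks by at most $e$, since the bilinear form $(a,b)\mapsto\pi(ab)$ has rank at most $e$. The resulting rank is $O(n^{1-\delta_1})$, so $\delta=\delta_1/2$ suffices. ∎

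## VII. Lower Bound

For comparison, we recall the counting argument behind the lower bounds of [2], [3].

**Theorem 6.** *If Alice sends $a$ bits and Bob sends $b$ bits, then $ma+\lceil n/m\rceil b\ge n$ for every integer $m$ with $1\le m\le n$.*

*Proof.* Collect Alice's messages for $x\in[m]$ and Bob's messages for the multiples $y$ of $m$ in $[n]$. Every position of the table is the sum of one such $x$ and one such $y$. These messages therefore determine all $n$ bits of the table. ∎

Taking $m=\lceil\sqrt n\rceil$ gives $\mathrm{SI}(n)=\Omega(\sqrt n)$. Taking $m=2b$, for $1\le b\le n/4$, gives $ab\ge n/8$. Thus, for $\epsilon<1$, the protocol in Theorem 5 must have $\delta\le\epsilon$. The polynomial form of its saving cannot be improved, although our value of $\delta$ is far smaller than $\epsilon$.

## VIII. Conclusions

The polynomial savings known for powers of small groups extend to all cyclic groups, both for simultaneous messages and for matrix rigidity. In each case, a lattice encoding that respects addition supplies the product structure that the group lacks.

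The optimal exponent for Sum-Index now lies between $1/2$ and $0.83$. We do not know whether cyclic groups can reach the exponent $0.73$ known for $\mathbb Z_2^t$. It also remains to find the true dependence of the exponent on $k$ in Theorem 3, and of $\delta$ on $\epsilon$ in Theorem 4.

## Appendix: Proof of Theorem 2

Let $X+5$ and $Y+5$ be independent binomial variables with parameters $(10,1/2)$, and let $S=X+Y$. Then $\mathbb E S^2=\mathbb E(X-Y)^2=5$ and
$$H(X)=10\ln2-2^{-10}\sum_{j=0}^{10}\binom{10}j\ln\binom{10}j>1.875 .$$

Define
$$Q(c\mid x)=\frac1K\exp\Big(-\frac{(c-0.8x)^2}5\Big),\qquad K=(1+10^{-6})\sqrt{5\pi}.$$
By Poisson summation,
$$\sum_{c\in\mathbb Z}e^{-(c-a)^2/5}\le\sqrt{5\pi}\sum_{j\in\mathbb Z}e^{-5\pi^2j^2}\le K$$
for every real $a$. Hence $\sum_cQ(c\mid x)\le1$. The factor $0.8$ plays the role of the MMSE scaling in [9], [11].

Choose the conditional distribution
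$$P(c\mid x,y)=\frac{\sqrt{Q(c\mid x)Q(c\mid y)}\ \,0.6^{\,w(x+y-c)}}{Z(x,y)}\qquad\text{for }|x+y-c|\le3,$$
where $Z(x,y)$ is the normalizing constant. This distribution is symmetric in $x$ and $y$, so Theorem 1 applies. Nonnegativity of relative entropy and the symmetry give
$$I(Y;C\mid X)\le\mathbb E\ln\frac{P(C\mid X,Y)}{Q(C\mid X)}=\mu\ln0.6-\mathbb E\ln Z(X,Y).$$
Taking $t=0.36$ in (1) gives $g(\mu/2)\le-\ln0.64-\mu\ln0.6$. Adding the two bounds, we get
$$I(Y;C\mid X)+g(\mu/2)\le-\ln0.64-\mathbb E\ln Z(X,Y).\tag{7}$$

With $s=x+y$ and $z=s-c$, we have
$$\tfrac12\big[(c-0.8x)^2+(c-0.8y)^2\big]=(0.6s-z)^2+0.16(x-y)^2 .$$
It follows that
$$-\mathbb E\ln Z(X,Y)=\ln K+0.52-\mathbb E\ln m(S),\qquad m(s)=\sum_{z=-3}^{3}0.6^{\,w(z)}\,e^{-z^2/5+0.24\,sz}.\tag{8}$$

The function $\psi(s)=\ln m(s)+\ln m(-s)$ is even and convex, so it is nondecreasing in $|s|$. Direct evaluation gives the following table. The probability in the last row is that of $|S|\ge6$.

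| $s$ | $2^{20}\Pr(\lvert S\rvert=s)$ | $m(s)\ge$ | $m(-s)\ge$ | $\psi(s)\ge$ |
|---|---|---|---|---|
| 0 | 184756 | 1.961 | 1.961 | 1.346 |
| 1 | 335920 | 2.079 | 1.937 | 1.393 |
| 2 | 251940 | 2.308 | 2.005 | 1.532 |
| 3 | 155040 | 2.688 | 2.181 | 1.768 |
| 4 | 77520 | 3.295 | 2.507 | 2.111 |
| 5 | 31008 | 4.265 | 3.059 | 2.568 |
| 6 | 12392 | 5.841 | 3.983 | 3.146 |

Since $S$ is symmetric, $\mathbb E\ln m(S)=\frac12\mathbb E\,\psi(S)\ge0.791$. Also, $-\ln0.64<0.4463$ and $\ln K<1.3771$. By (7) and (8),
$$\rho\le\frac{0.4463+1.3771+0.52-0.791}{1.875}<0.829 .$$
Theorem 1 now gives $\mathrm{SI}(n)=O(n^{0.83})$. ∎
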